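\documentclass{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}

\title{Eventual regularization of compressible flows with fractional viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\lap}{\Delta}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\br}{\bar\rho}
\newcommand{\bu}{\bar u}
\newcommand{\hh}{\langle h\rangle}
\DeclareMathOperator{\dv}{div}

\begin{document}
\maketitle

\begin{abstract}
We show that all finite energy weak solutions of the periodic isentropic Euler equations with fractional viscosity are smooth and free of vacuum after a finite time. The dimension, the size of the data and the order $2s\in(0,2)$ of the viscosity are arbitrary. We treat three forms of the viscosity, two of which require a lower bound on the adiabatic exponent.
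\end{abstract}

\section{Introduction}
We study the equations of an isentropic gas with fractional viscosity
\begin{equation}\label{e:main}
\begin{aligned}
\rho_t+\dv(\rho u)&=0,\\
(\rho u)_t+\dv(\rho u\otimes u)+\nabla\rho^\gamma+\cL_\rho u&=0,
\end{aligned}
\end{equation}
on $\T^d=\R^d/\mathbb Z^d$. Here $0<s<1$, $\mu>0$ and
\[
\cL_\rho u(x)=\mu\ \mathrm{p.v.}\!\int_{\R^d}\omega(\rho(x),\rho(y))\,\frac{u(x)-u(y)}{|x-y|^{d+2s}}\dd y .
\]
The weight $\omega$ and the exponent $\gamma>1$ are as in one of the following cases.
\begin{enumerate}
\item[(a)] $\omega=1$ and $\gamma>\frac d{2s}$.
\item[(b)] $\omega(\rho,\rho')=\frac12(\rho+\rho')$, with no further condition on $\gamma$.
\item[(c)] $\omega(\rho,\rho')=\rho\rho'$ and $\gamma>\frac{2d}{d+2-2s}$.
\end{enumerate}
In case (a), $\cL_\rho$ is a multiple of $(-\lap)^s$ and \eqref{e:main} is the fractional compressible Navier--Stokes system. The condition on $\gamma$ corresponds to the condition $\gamma>d/2$ of the classical theory \cite{Lions,FNP}. Case (b) is a nonlocal form of the shallow water viscosity $-\dv(\rho\nabla u)$. Case (c) is the Euler-alignment system with pressure and a strongly singular kernel. There the condition on $\gamma$ ensures that a smooth velocity has finite dissipation whenever $\rho\in L^\gamma$.

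The scalar model for \eqref{e:main} is the fractional Burgers equation, which forms shocks when $s<1/2$ \cite{ADV,KNS,DDL}. Chan, Czubak and Silvestre \cite{CCS}, following the work of Silvestre on the quasi-geostrophic equation \cite{S}, found that for $s$ slightly below $1/2$ its vanishing viscosity solutions are H\"older continuous from some time on. Kiselev \cite{K} obtained eventual regularity in the whole supercritical range, as did Dabkowski \cite{Dab} for the quasi-geostrophic equation. These proofs depend on the maximum principle for a scalar unknown. Leray's theorem on the eventual regularity of incompressible flows \cite{Leray} depends instead on the fact that the dissipation controls a subcritical norm. Neither tool is available for \eqref{e:main}.

For the system, global regularity is known for data close to a constant in a strong norm. See \cite{WZ} for case (a), and \cite{CTT,BMTX,BTX,CJ} for the regularity theory in case (c). For large smooth data without vacuum, Constantin, Drivas and Shvydkoy \cite{CDS} proved global regularity in case (c) when $d=1$ and $s>5/6$. In the other direction, distributional solutions in case (a) are not unique \cite{LQZZ}. We know of no earlier result on the smoothness of large weak solutions of \eqref{e:main}.

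In this paper we show that every weak solution which satisfies the energy inequality is eventually smooth. Its density may at first be discontinuous, unbounded, and zero on open sets. All of this disappears in finite time, although there is no diffusion in the equation for $\rho$.

As in \cite{CCS}, the proof is a competition between an improvement of oscillation and a loss at small scales. Our measure of oscillation is the relative energy \cite{Daf,FJN} between the weak solution and a smooth one. We show that after a very short time it can be divided by four, at the cost of a small change in the smooth solution (Section \ref{s:osc}). Both the times and the changes are summable. The scheme is in the tradition of excess decay arguments and of the smoothing iteration of Moser \cite{Moser}. A comparison of weak and strong solutions was used to prove $\eps$-regularity for incompressible flows in \cite{ABP}.

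The main difficulty is that the dissipation says nothing about oscillations and concentrations of the density. For $s=1$ these are handled by renormalizing the continuity equation \cite{Lions,FNP,BJ}, which needs a full derivative of $u$. Our replacement is Lemma \ref{l:density}. We use the cross term of the Bresch--Desjardins entropy \cite{BD} at each scale separately, and we add up the scales by means of a concavity inequality along the heat flow.

Our main theorem is the following. Weak solutions are defined in Section \ref{s:notion}.

\begin{thm}\label{mainthm}
Let $d\ge1$ and $0<s<1$, and assume (a), (b) or (c). For every $E_0>0$ there are $T^*,\lambda>0$, depending only on $E_0,d,s,\gamma,\mu$, with the following property. Every weak solution of \eqref{e:main} with mass one and energy at most $E_0$ is $C^\infty$ in $\T^d\times[T^*,\infty)$ and satisfies $\frac12\le\rho\le2$ there. Moreover, if $u_\infty=\int\rho u\dd x$, then
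\[
\norm{\rho(t)-1}_{C^k}+\norm{u(t)-u_\infty}_{C^k}\le C_ke^{-\lambda t}\qquad\text{for all }t\ge T^*,\ k\ge0 .
\]
One can take $T^*\to0$ as $E_0\to0$.
\end{thm}

The same estimate for the density also gives solutions to which the theorem applies.

\begin{thm}\label{t:exist}
Assume (a) or (b). Let $\rho_0\ge0$ have mass one, with $\rho_0\in L^\gamma$ and $\rho_0|u_0|^2\in L^1$. Then \eqref{e:main} has a global weak solution with initial data $(\rho_0,\rho_0u_0)$, whose energy does not exceed that of the data.
\end{thm}

\begin{remark}
Theorem \ref{mainthm} cannot be expected for the classical viscosity, for which jumps of the density persist forever \cite{Hoff}. We do not prove the existence of large weak solutions in case (c). We also make no claim about uniqueness before $T^*$.
\end{remark}

\medskip
\noindent Notation:\\
Functions on $\T^d$ are regarded as periodic functions on $\R^d$, and $\norm\cdot_q$ is the norm of $L^q(\T^d)$. Integrals in $x$ are over $\T^d$, and integrals in $h,y,z$ are over $\R^d$.\\
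$g^h(x)=g(x+h)$, \ $\delta_hg=g^h-g$, \ $\hh=\min(|h|,1)$, \ $\mathrm d\nu=\mu|h|^{-d-2s}\dd h$.\\
$G_\ell$ is the Gaussian density with covariance $\ell^2I$, and $g_\ell=G_\ell*g$. Thus $\partial_\ell g_\ell=\ell\lap g_\ell$.

\section{Preliminaries}

\subsection{Weak solutions}\label{s:notion}
We write $\omega_\rho=\omega(\rho,\rho^h)$ and
\[
\cB_\rho(u,v)=\frac12\iint\omega_\rho\,\delta_hu\cdot\delta_hv\dd x\dd\nu ,
\]
which equals $\int v\cdot\cL_\rho u$ for smooth functions. The energy and the dissipation are
\[
E(t)=\int\frac12\rho|u|^2+\frac{\rho^\gamma-1}{\gamma-1}\dd x,\qquad D(t)=\cB_\rho(u,u).
\]
A \emph{weak solution} is a pair of measurable functions $\rho\ge0$ and $u$ on $\T^d\times(0,\infty)$, with $E\in L^\infty$ and $D\in L^1_{loc}$, such that \eqref{e:main} and
\begin{equation}\label{e:energy}
E'+D\le0
\end{equation}
hold in the sense of distributions. This is the form of the energy inequality used in \cite{FNP}. The term $\cL_\rho u$ acts on a test function $\varphi$ as $\cB_\rho(u,\varphi)$, which makes sense by Lemma \ref{l:weights}. We do not assume a local energy inequality or a renormalized continuity equation.

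Mass and momentum are conserved. We always take $\int\rho=1$, which can be arranged by changing the units and the value of $\mu$. We call $t$ a \emph{good time} if it is a Lebesgue point of the map $t\mapsto(E,\rho,\rho u)\in\R\times L^1\times L^1$. Almost every time is good. Constants $C,c$ may depend on $d,s,\gamma,\mu$ and on an upper bound $E_0$ for $E$.

\subsection{The relative energy}
Let $0\le\eta\le\frac14$. A \emph{reference solution of size $\eta$} is a smooth solution $(\br,\bu)$ of \eqref{e:main} on some time interval, with $\norm{(\br-1,\bu)(t)}_{C^2}\le\eta$. Our constants will not depend on $\eta$. Given a weak solution and a reference solution, we set
\[
a=\rho-\br,\qquad w=u-\bu,\qquad j=\rho w,\qquad S=\rho w\otimes w,\qquad \pi=\rho^\gamma-\br^\gamma ,
\]
and
\[
P(\rho|\br)=\frac{\pi-\gamma\br^{\gamma-1}a}{\gamma-1},\qquad
\cE=\int\frac12\rho|w|^2+P(\rho|\br)\dd x,\qquad \cD=\cB_\rho(w,w).
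\]
For the reference solution $(1,0)$ we have $\cE=E$ and $\cD=D$. In general $\cE\le C$. Uniformly for $\frac12\le\br\le2$,
\begin{equation}\label{e:P}
P(\rho|\br)\simeq(\rho-\br)^2\ \text{ if }\rho\le3,\qquad P(\rho|\br)\simeq\rho^\gamma\ \text{ if }\rho>3 .
\end{equation}
Let $\Phi(z)=\sqrt{1+|z|^2}-1$, a convex function comparable to $\min(|z|,|z|^2)$. We have $|j|^2\le3\rho|w|^2$ where $\rho\le3$, and $|j|\le\rho+\rho|w|^2$ everywhere. So \eqref{e:P} gives
\begin{equation}\label{e:Phi}
\int\Phi(a)+\Phi(j)+\Phi(\pi)\le C\cE,\qquad \norm a_1+\norm j_1+\norm\pi_1\le C\cE^{1/2}.
\end{equation}
We will combine this with the elementary inequality
\begin{equation}\label{e:prod}
|z||z'|\le C\max(1,|z|)\big(\Phi(z)+\Phi(z')\big).
\end{equation}

The restrictions on $\gamma$ enter only through the next lemma, which does not use the equations. Let $\sigma=\rho\mathbf 1_{\{\rho>3\}}$. Put $\Sigma=\sigma+\sigma^h$ in cases (a) and (b), and $\Sigma=\sigma+\sigma^h+\sigma\sigma^h$ in case (c). Then
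\begin{equation}\label{e:omega}
\omega_\rho\le C(1+\Sigma),\qquad|\omega_\rho-\omega_{\br}|\le C(|a|+|a^h|+\Sigma).
\end{equation}
We also define
\[
V_\ell(x)=\iint G_\ell(x-y)G_\ell(x-z)\rho(y)\rho(z)|w(y)-w(z)|^2\dd y\dd z .
\]

\begin{lemma}\label{l:weights}
There is a $\kappa$ with $0<4\kappa<\min(2s,2-2s)$ such that, for $0<\ell\le R$,
\begin{align}
\iint\Sigma\,\hh^{2-4\kappa}\dd x\dd\nu&\le C\cE,\label{e:w1}\\
\int\frac{V_\ell}{1+\rho_\ell}\dd x&\le C_R\,\ell^{4\kappa}\cD.\label{e:w2}
\end{align}
In cases (a) and (b) we also have
\begin{equation}\label{e:w3}
\iint G_\ell(h)\,\rho\,|\delta_hw|^2\dd x\dd h\le C_R\,\ell^{4\kappa}\cD .
\end{equation}
\end{lemma}

\begin{proof}
We require in addition that $4\kappa<2s-d/\gamma$ in case (a), and that $4\kappa<d+2-2s-2d/\gamma$ in case (c).

The measure $\hh^{2-4\kappa}\dd\nu$ is finite, and $\norm\sigma_q^q\le C\cE$ for $1\le q\le\gamma$. This takes care of the terms $\sigma+\sigma^h$ in \eqref{e:w1}. In case (c) let $q=\min(\gamma,2)$. The periodization of the density of $\hh^{2-4\kappa}\dd\nu$ is at most $C(1+|h|^{2-4\kappa-2s-d})$ on $[-\frac12,\frac12]^d$. It belongs to $L^{q'/2}$ because $2d/q<d+2-2s-4\kappa$. By Young's inequality, the term $\sigma\sigma^h$ contributes at most $C\norm\sigma_q^2\le C\cE^{2/q}\le C\cE$.

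Next, $G_\ell(h)\dd h\le C\ell^{2s}\dd\nu$. This proves \eqref{e:w3} in case (b). It also proves \eqref{e:w2} in case (c), since
\begin{equation}\label{e:intV}
\int V_\ell\dd x=\iint G_{\sqrt2\ell}(h)\,\rho\rho^h|\delta_hw|^2\dd x\dd h .
\end{equation}
In case (a), \eqref{e:w3} follows from the H\"older and Sobolev inequalities:
\[
\int\rho|\delta_hw|^2\le\norm\rho_\gamma\norm{\delta_hw}_{2\gamma'}^2\le C\norm{\delta_hw}^2_{\dot H^{d/(2\gamma)}}\le C|h|^{2s-d/\gamma}\cD .
\]
Finally, \eqref{e:w3} implies \eqref{e:w2}, because
\[
V_\ell(x)\le4\rho_\ell(x)\int G_\ell(x-y)\rho(y)|w(y)-w(x)|^2\dd y.\qedhere
\]
\end{proof}

\subsection{Smooth solutions}
We will restart a smooth solution infinitely many times. For this we need a form of the local theory (compare \cite{CTT}) in which the constant tends to one with the time step. We use the symmetrizing variables
\[
U=(\zeta,u),\qquad\zeta=\zeta(\rho)=\tfrac{2\sqrt\gamma}{\gamma-1}\big(\rho^{(\gamma-1)/2}-1\big),
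\]
and we fix an integer $k_0>\frac d2+2$.

\begin{lemma}\label{l:smooth}
If $U(0)$ is smooth and $\norm{U(0)}_{H^{k_0}}$ is small enough, then \eqref{e:main} has a smooth solution for $0\le t\le1$, and
\[
\norm{U(t)}_{H^k}\le e^{C_kt}\norm{U(0)}_{H^k}\qquad\text{for every integer }k\ge k_0.
\]
\end{lemma}

\begin{proof}
Let $A=\cL_1$, which is a multiple of $(-\lap)^s$. Since $\omega$ is affine in its second argument, the system reads
\begin{align*}
\zeta_t+u\cdot\nabla\zeta+(\sqrt\gamma+\tfrac{\gamma-1}2\zeta)\dv u&=0,\\
u_t+u\cdot\nabla u+(\sqrt\gamma+\tfrac{\gamma-1}2\zeta)\nabla\zeta+\alpha_1Au&=\alpha_2\Gamma,\qquad\Gamma=\int\delta_h\rho\,\delta_hu\dd\nu ,
\end{align*}
where $\alpha_1=\omega(\rho,\rho)/\rho$ and $\alpha_2=\partial_2\omega(\rho,\rho)/\rho$. We estimate $U$ in $H^k$ as long as $\norm{(\rho-1,u)}_{C^2}\le\frac14$, using the standard product, commutator and composition inequalities \cite[Chapter 13]{Taylor}.

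The first order part is symmetric and contributes at most $C_k\norm U_{H^k}^2$. If $v=\partial^mu$ with $|m|\le k$, then
\[
\int\alpha_1v\cdot Av=\frac12\iint\alpha_1|\delta_hv|^2\dd x\dd\nu+\frac12\int|v|^2A\alpha_1\ge c\norm v_{H^s}^2-C\norm v_2^2 .
\]
Since $k-1+2s\le k+s$, we have $\norm{[\partial^m,\alpha_1]Au}_2\le C_k(\norm u_{H^{k+s}}+\norm U_{H^k})$. Moreover,
\[
\norm{\delta_h\rho\,\delta_hu}_{H^{k-s}}\le C_k\big(\norm{\delta_h\rho}_{H^{k-s}}\norm{\delta_hu}_\infty+\norm{\delta_h\rho}_\infty\norm{\delta_hu}_{H^{k-s}}\big)\le C_k\hh^{1+s}\norm U_{H^k}.
\]
As $\hh^{1+s}$ is $\nu$-integrable and $\Gamma$ is bounded, $\norm{\alpha_2\Gamma}_{H^{k-s}}\le C_k\norm U_{H^k}$. Altogether,
\[
\frac{\mathrm d}{\mathrm dt}\norm U_{H^k}^2+c_k\norm u_{H^{k+s}}^2\le C_k\norm U_{H^k}\big(\norm U_{H^k}+\norm u_{H^{k+s}}\big).
\]
Young's inequality gives the stated bound. The case $k=k_0$ keeps the $C^2$ norm below $\frac14$ up to time one. The same computation applies to the Fourier truncations of the system, and the solution is obtained as their limit.
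\end{proof}

\subsection{A comment on scaling}
The functions $(\rho,u)(rx,rt)$ solve \eqref{e:main} with $\mu$ replaced by $r^{1-2s}\mu$. So for $s<1/2$ the viscosity vanishes as we zoom in. For every $s$, the same change of variables multiplies the energy by $r^{-d}$, so a solution of small energy may be far from constant at small scales. For this reason we do not rescale. At step $n$ of our iteration the relative energy will be $4^{-n}$, and we will correct the reference solution only down to a scale which is a negative power of $n$.

The source of the smoothing can be seen by linearizing at $(1,0)$. The acoustic modes $e^{zt+i\xi\cdot x}$ satisfy $z^2+c|\xi|^{2s}z+\gamma|\xi|^2=0$. For large $\xi$, the slower one decays at a rate comparable to $|\xi|^{\min(2s,2-2s)}$. This rate is unbounded exactly when $0<s<1$.

\section{Energy decay}

We begin with the estimate for the density, which will be used both here and in the next section. Consider a weak solution and a reference solution of size $\eta$. Let $L=2^{\gamma+2}$ and $p_0=(1+\eta)^\gamma$, so that $a\ge-2$ and $\pi+p_0\ge0$. Define
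\[
\beta(a)=L\log(1+a/L),\qquad b(a,\pi)=\beta(a)(\pi+p_0)-p_0a .
\]
For $a\ge-2$ we have $\beta(a)\ge-4$ and
\begin{equation}\label{e:beta}
\tfrac12\min(|a|,L)\le|\beta(a)|\le2|a|,\qquad0\le a-\beta(a)\le\tfrac1L|a|\min(|a|,L).
\end{equation}
The pressure difference $\pi$ has the sign of $a$, and $|\pi|\ge(\frac34)^{\gamma-1}|a|$. By the choice of $L$ it follows that $p_0(a-\beta(a))\le\frac12\beta(a)\pi$. Together with \eqref{e:P}, this gives
\begin{equation}\label{e:coercive}
b(a,\pi)\ge\tfrac12\beta(a)\pi\ge c_0P(\rho|\br).
\end{equation}
The quantity that we follow from scale to scale is
\[
J(\ell)=\int b(a_\ell,\pi_\ell)\dd x,\qquad J(0)=\int b(a,\pi)\dd x .
\]
Note that $\pi_\ell$ is the mollified pressure difference. It is not a function of $a_\ell$.

\begin{lemma}\label{l:density}
For good times $t_1<t_2$ and $0<r\le R$,
\[
\int_{t_1}^{t_2}\big(J(0)-J(r)\big)\dd t\le C_R\,r^\kappa\Big(\cE(t_1)+\cE(t_2)+\int_{t_1}^{t_2}\big(\sqrt{\cE\cD}+\eta\cE\big)\dd t\Big).
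\]
\end{lemma}

\begin{proof}
In this proof $0<\ell\le R$ and constants may depend on $R$. Let $f=\beta(a_\ell)$ and $\Lambda=\log(e+1/\ell)$.

\emph{Step 1: concavity.} The integral of $a_\ell$ does not depend on $\ell$. Since $\beta''\le0$ and $\pi_\ell+p_0\ge0$, integration by parts gives
\begin{equation}\label{e:mono}
-\partial_\ell J=\ell\int\beta''(a_\ell)|\nabla a_\ell|^2(\pi_\ell+p_0)+2\ell\int\nabla f\cdot\nabla\pi_\ell\le2\ell\int\nabla f\cdot\nabla\pi_\ell .
\end{equation}

\emph{Step 2: the equation at scale $\ell$.} Subtracting the equations of the two solutions, we find
\begin{align*}
a_t+\partial_k(\bu^ka)+\dv j&=0,\\
j_t+\partial_k(\bu^kj)+\dv S+\nabla\pi&=-j\cdot\nabla\bu-aY-\cL_\rho u+\cL_{\br}\bu .
\end{align*}
Here repeated indices are summed and $Y=\bu_t+\bu\cdot\nabla\bu$. The equation for $\bu$ shows that $|Y|\le C\eta$. After mollification, $a_\ell$ and $j_\ell$ are smooth in $x$ and absolutely continuous in $t$. We may therefore differentiate $I=\int\nabla f\cdot j_\ell$ in time, and we obtain
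\begin{equation}\label{e:cross}
\int\nabla f\cdot\nabla\pi_\ell=-\partial_tI+T_1+T_2+T_3+T_4,
\end{equation}
where, with $\phi=G_\ell*\nabla f$,
\begin{align*}
T_1&=\int\beta'(a_\ell)\big[(\dv j_\ell)^2-\nabla\rho_\ell\cdot\dv S_\ell\big],\\
T_2&=\int\beta'(a_\ell)\nabla\br_\ell\cdot\dv S_\ell-\int\nabla f\cdot(j\cdot\nabla\bu+aY)_\ell,\\
T_3&=\int\beta'(a_\ell)\big[\dv j_\ell\ \partial_k(\bu^ka)_\ell-\nabla a_\ell\cdot\partial_k(\bu^kj)_\ell\big],\\
T_4&=\cB_{\br}(\bu,\phi)-\cB_\rho(u,\phi).
\end{align*}

\emph{Step 3: bounds for $f$.} Write $g^*=\big((1+|y|^2/\ell^2)G_\ell\big)*|g|$, so that $|\nabla g_\ell|\le C\ell^{-1}g^*$. We claim that
\begin{equation}\label{e:star}
\rho^*\le C\Lambda(1+\rho_\ell).
\end{equation}
The region $|y|^2\le8d\Lambda\ell^2$ contributes at most $C\Lambda\rho_\ell$. Outside of it, the kernel is at most $Ce^{-|y|^2/8\ell^2}G_{2\ell}\le Ce^{-d\Lambda}G_{2\ell}$, and $\rho_{2\ell}\le C(1+\ell^{-d})$ because the mass is one. This proves \eqref{e:star}.

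Now $\beta'(a_\ell)\le C/(1+\rho_\ell)$ and $|a_\ell|\le C(1+\ell^{-d})$. Hence
\[
|f|+\ell|\nabla f|+\beta'(a_\ell)a^*\le C\psi,\qquad\text{where }\psi=\min(\Lambda,a^*).
\]
By \eqref{e:Phi}, \eqref{e:prod} and Jensen's inequality,
\[
\int\psi\,(a^*+j^*)\le C\Lambda\cE .
\]
It follows at once that
\begin{equation}\label{e:I}
\norm f_2^2\le C\Lambda\cE,\qquad|I|\le C\Lambda\ell^{-1}\cE,\qquad|T_2|\le C\eta\Lambda\ell^{-1}\cE .
\end{equation}

\emph{Step 4: the convective terms.} The two terms in $T_1$ are too large separately, but they cancel when $w$ is constant. In fact the bracket in $T_1$ equals
\[
\iint\big[\nabla G_\ell(x-y)\cdot(w(y)-w(z))\big]\big[\nabla G_\ell(x-z)\cdot w(z)\big]\rho(y)\rho(z)\dd y\dd z .
\]
By Cauchy--Schwarz, its absolute value is at most $\ell^{-2}\big(V_\ell\,\rho^*(\rho|w|^2)^*\big)^{1/2}$. Using \eqref{e:star} and \eqref{e:w2}, we get
\[
|T_1|\le C\ell^{-2}\Big(\Lambda\cE\int\frac{V_\ell}{1+\rho_\ell}\Big)^{1/2}\le C\Lambda\ell^{2\kappa-2}\sqrt{\cE\cD}.
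\]

For $T_3$ we use that $|\partial_k(\bu^kg)_\ell-\bu\cdot\nabla g_\ell|\le C\eta g^*$, since $\bu$ is Lipschitz. So up to an error of at most $C\eta\ell^{-1}\int\psi j^*$, the term $T_3$ equals
\[
\int\dv j_\ell\ \bu\cdot\nabla f-\partial_if\,\bu^k\partial_kj_\ell^i=\int f\big(\partial_i\bu^k\,\partial_kj^i_\ell-\dv\bu\,\dv j_\ell\big).
\]
Thus $|T_3|\le C\eta\Lambda\ell^{-1}\cE$.

\emph{Step 5: the viscous term.} We have
\[
\norm{\delta_h\nabla G_\ell}_{L^1(\R^d)}\le C\ell^{-2}\min(|h|,\ell)\le C\theta_h,\qquad\theta_h=\ell^{2\kappa-2}\hh^{1-2\kappa}.
\]
Therefore $\norm{\delta_h\phi}_\infty\le C\Lambda\theta_h$ and $\norm{\delta_h\phi}_2\le C\Lambda\theta_h\cE^{1/2}$. By \eqref{e:omega} and \eqref{e:w1},
\[
\cB_\rho(\phi,\phi)\le C\Lambda^2\ell^{4\kappa-4}\cE.
\]
We use the $L^2$ bound for $\delta_h\phi$ where $|a|\le1$ and the $L^\infty$ bound elsewhere, and we do the same for $a^h$. This gives $\int(|a|+|a^h|)|\delta_h\phi|\le C\Lambda\theta_h\cE$. Since
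\[
T_4=-\cB_\rho(w,\phi)+\frac12\iint(\omega_{\br}-\omega_\rho)\,\delta_h\bu\cdot\delta_h\phi\dd x\dd\nu
\]
and $|\delta_h\bu|\le C\eta\hh$, another application of \eqref{e:omega} and \eqref{e:w1} yields
\[
|T_4|\le C\Lambda\ell^{2\kappa-2}\big(\sqrt{\cE\cD}+\eta\cE\big).
\]

\emph{Step 6: summing over the scales.} We insert these bounds in \eqref{e:cross} and \eqref{e:mono}, and integrate over $t_1<t<t_2$ and $\ell_0<\ell<r$. Since $\int_0^r\Lambda\ell^{2\kappa-1}\dd\ell\le Cr^\kappa$, we obtain the statement with $J(\ell_0)$ in place of $J(0)$. The function $b(a_\ell,\pi_\ell)$ is the sum of $(\beta(a_\ell)+4)(\pi_\ell+p_0)\ge0$ and of terms whose integral does not depend on $\ell$. So Fatou's lemma allows us to send $\ell_0\to0$.
\end{proof}

\begin{thm}\label{t:decay}
A weak solution with $\int\rho u=0$ satisfies $E(t)\le Ce^{-ct}$ at all good times.
\end{thm}

\begin{proof}
We use the reference solution $(1,0)$, with $\eta=0$ and $p_0=1$. The periodization of $G_1$ is bounded above and below. Since the momentum vanishes, \eqref{e:w2} with $\ell=1$ gives
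\[
\int\rho|u|^2=\frac12\int_{\T^d}\int_{\T^d}\rho(x)\rho(x')|u(x)-u(x')|^2\dd x\dd x'\le CD .
\]
By \eqref{e:coercive}, then, $c_0E\le J(0)+CD$.

The function $a$ has mean zero, so $\norm{a_R}_\infty\le e_R\norm a_1$ with constants $e_R\to0$ as $R\to\infty$. Also $|b(a_R,\pi_R)|\le2|a_R||\pi_R|+a_R^2$ by \eqref{e:beta}. Hence $|J(R)|\le Ce_RE$ by \eqref{e:Phi}. We fix $R$ so large that
\[
\tfrac12c_0E\le J(0)-J(R)+CD .
\]
Lemma \ref{l:density} and \eqref{e:energy} now give
\[
\int_{t_1}^{t_2}E\le CE(t_1)+C\int_{t_1}^{t_2}\sqrt{ED}\le CE(t_1)+\frac12\int_{t_1}^{t_2}E .
\]
As $E$ is nonincreasing on the set of good times, $(t_2-t_1)E(t_2)\le CE(t_1)$. So the energy is halved in a fixed amount of time, and the theorem follows.
\end{proof}

\section{The oscillation lemma}\label{s:osc}

We first need to know that the relative energy cannot grow quickly. This takes some care, because in case (c) we have no control of the velocity in the vacuum.

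\begin{lemma}\label{l:stable}
For any reference solution, and good times $t_1<t_2\le t_1+1$ in its interval of definition,
\[
\cE(t_2)+\int_{t_1}^{t_2}\cD\dd t\le C\cE(t_1).
\]
\end{lemma}

\begin{proof}
We test the momentum equation with $\bu$ and the continuity equation with $\frac12|\bu|^2-\frac\gamma{\gamma-1}\br^{\gamma-1}$. Combined with \eqref{e:energy} and the equations for $(\br,\bu)$, this gives the usual relative energy inequality (see \cite{FJN})
\[
\cE'+\cD\le-\int\big(S:\nabla\bu+(\gamma-1)P(\rho|\br)\dv\bu\big)+\mathcal R,\qquad
\mathcal R=\int\frac j{\br}\cdot\cL_{\br}\bu-\cB_\rho(\bu,w).
\]
The first integral is at most $C\cE$ in absolute value. Good times are Lebesgue points of $\cE$. By Gronwall's inequality, it is enough to prove at a fixed time that
\begin{equation}\label{e:R}
|\mathcal R|\le C\big(\cE+\sqrt{\cE\cD}\big).
\end{equation}

We replace $w$ by a Whitney type extension from the region where the density is close to one. Let
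\[
\Omega=\{|a|\le\tfrac14\},\qquad F=\{x:\ |B_r(x)\cap\Omega|\ge\tfrac12|B_r|\text{ for all }r>0\}.
\]
The set $F$ is closed and is contained in $\Omega$ up to a null set. By the maximal theorem, $|\T^d\setminus F|\le C|\T^d\setminus\Omega|\le C\cE$. Define
\[
g(x)^2=\mathbf 1_\Omega(x)\int\mathbf 1_\Omega(x+h)|\delta_hw(x)|^2\dd\nu .
\]
Since $\rho\ge\frac12$ on $\Omega$, we have $\norm g_2^2\le C\cD$. Suppose that $B$ is a ball of radius $4r$ with $|B\cap\Omega|\ge c|B|$, and let $w_B$ be the mean of $w$ on $B\cap\Omega$. By Cauchy--Schwarz,
\begin{equation}\label{e:poinc}
|w(z)-w_B|\le Cr^sg(z)\qquad\text{for }z\in B\cap\Omega .
\end{equation}

If $F$ is empty we put $\tilde w=0$. Otherwise let $d_F(x)$ be the distance from $x$ to $F$. For $x\in F$ put $\tilde w(x)=w(x)$. For $x\notin F$ put $\tilde w(x)=\int k_x(z)w(z)\dd z$, where $k_x$ is the probability density proportional to
\[
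\mathbf 1_\Omega(z)\,\big(3d_F(x)-|x-z|\big)_+ .
\]
The integral of this last function is comparable to $d_F(x)^{d+1}$, as one sees from the ball of radius $d_F(x)$ around a nearest point of $F$. We claim that
\begin{equation}\label{e:ext}
\norm{\tilde w}_2\le C\cE^{1/2},\qquad\norm{\delta_h\tilde w}_2\le C\hh^s\cD^{1/2}.
\end{equation}
The first bound holds because $|\tilde w|\le CM(\mathbf 1_\Omega w)$, where $M$ is the maximal operator. For the second, by periodicity it suffices to show that for $x,y$ outside a null set
\[
|\tilde w(x)-\tilde w(y)|\le C|x-y|^s\big(Mg(x)+Mg(y)\big).
\]
Let $r=\max(|x-y|,d_F(x),d_F(y))$ and $B=B_{4r}(x)$. This ball contains a ball of radius $r$ centered in $F$, and it contains the supports of $k_x$ and $k_y$ when these are defined. By \eqref{e:poinc}, $|\tilde w(x)-w_B|\le Cr^sMg(x)$, and the same holds at $y$. This settles the case $|x-y|\ge r/2$. In the other case $d_F(x)$ and $d_F(y)$ lie in $[r/2,r]$, so that $|k_x-k_y|\le C|x-y|r^{-d-1}$. Then
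\[
|\tilde w(x)-\tilde w(y)|\le\int|k_x-k_y||w-w_B|\dd z\le C|x-y|r^{s-1}Mg(x),
\]
and \eqref{e:ext} is proved.

Using $\int\tilde w\cdot\cL_{\br}\bu=\cB_{\br}(\bu,\tilde w)$, we write
\[
\mathcal R=\int\Big(\frac j{\br}-\tilde w\Big)\cdot\cL_{\br}\bu+\frac12\iint(\omega_{\br}\,\delta_h\tilde w-\omega_\rho\,\delta_hw)\cdot\delta_h\bu\dd x\dd\nu .
\]
Let $\chi=|a|$ on $F$ and $\chi=1$ outside $F$. Then $\chi\le1$ and $\norm\chi_2^2\le C\cE$. The first integrand is bounded by $C(\chi|\tilde w|+\mathbf 1_{F^c}|j|)$. Its integral is at most $C\cE$ by \eqref{e:ext}, \eqref{e:Phi} and \eqref{e:prod}. For the second, we distinguish whether or not $x$ and $x+h$ both lie in $F$, and find in either case
\[
|\omega_{\br}\,\delta_h\tilde w-\omega_\rho\,\delta_hw|\le C(\chi+\chi^h)\big(|\delta_h\tilde w|+\omega_\rho|\delta_hw|\big).
\]
By \eqref{e:ext}, the term with $\tilde w$ contributes at most $C\sqrt{\cE\cD}\int\hh^{1+s}\dd\nu$, and this integral is finite. By \eqref{e:omega} and \eqref{e:w1}, the term with $w$ contributes at most
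\[
C\cD^{1/2}\Big(\iint\big((\chi+\chi^h)^2+\Sigma\big)\hh^2\dd x\dd\nu\Big)^{1/2}\le C\sqrt{\cE\cD}.
\]
This proves \eqref{e:R}.
\end{proof}

\begin{lemma}\label{l:osc}
There is an $\eta\in(0,\frac14]$ with the following property. Let $\tau,r,\eps\in(0,1]$ satisfy
\begin{equation}\label{e:param}
r^\kappa\le\eta\tau,\qquad\eps^{1/2}\le\eta^2r^d .
\end{equation}
Let $t_0$ be a good time, and let $(\br,\bu)$ be a reference solution of size $\eta$ on $[t_0,t_0+\tau]$ with $\cE(t_0)\le\eps$. Then there is a good time $t_1\in(t_0,t_0+\tau)$ at which the smooth functions
\[
\hat\rho=\br+a_r,\qquad\hat u=\bu+j_r/\rho_r
\]
satisfy $\frac12\le\hat\rho\le\frac32$ and
\begin{align}
\hat\cE:=\int\frac12\rho|u-\hat u|^2+P(\rho|\hat\rho)\dd x&\le\frac\eps4,\label{e:gain}\\
\norm{\hat\rho-\br}_{C^k}+\norm{\hat u-\bu}_{C^k}&\le C_kr^{-N_k}\eps^{1/2}\qquad\text{for all }k.\label{e:cost}
\end{align}
The exponent $N_k$ depends only on $k$ and $d$.
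\end{lemma}

\begin{proof}
By Lemma \ref{l:stable}, $\cE\le C\eps$ at all good times of the interval, and $\int\cD\dd t\le C\eps$. We first work at a fixed good time. We have $\norm{g_r}_{C^k}\le C_kr^{-d-k}\norm g_1$ for any $g$. So \eqref{e:Phi} and \eqref{e:param} give, for small $\eta$,
\[
|a_r|+|\pi_r|\le C\eta^2\le\eta .
\]
In particular $\hat\rho$ and $\rho_r=\br_r+a_r$ lie in $[\frac12,\frac32]$. The same bound for $g_r$, applied to $a$, $j$ and $\rho$, proves \eqref{e:cost}.

For the kinetic part of $\hat\cE$ we use Jensen's inequality, and then \eqref{e:intV} and \eqref{e:w2}:
\begin{equation}\label{e:kin}
\int\rho\Big|w-\frac{j_r}{\rho_r}\Big|^2\le2\iint G_r(h)\rho\rho^h|\delta_hw|^2\dd x\dd h\le C\int V_r\le Cr^{4\kappa}\cD .
\end{equation}

We now compare the potential part with $J(0)-J(r)$. Let $\mathcal N=\{|a|>\eta\}$ and $v=a\mathbf 1_{\mathcal N^c}$, so that $\norm v_2^2\le C\eps$. Outside $\mathcal N$ we have $|\pi-\gamma v|\le C\eta|v|$. On $\mathcal N$ we have $|a|+|\pi|\le CP(\rho|\br)/\eta$. Hence the mollifications of $a\mathbf 1_{\mathcal N}$ and $\pi\mathbf 1_{\mathcal N}$ are bounded by $Cr^{-d}\eps/\eta\le C\eta\eps^{1/2}$. It follows that
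\[
\norm{a_r-v_r}_2+\norm{\pi_r-\gamma v_r}_2\le C\eta\eps^{1/2}.
\]
Near the origin, $b(z,z')=zz'-\frac{p_0}{2L}z^2+O(|z|^3+z^2|z'|)$. Let $\gamma_0=\gamma-\frac{p_0}{2L}\ge\frac12$. We use this expansion for $(a_r,\pi_r)$ everywhere and for $(a,\pi)$ outside $\mathcal N$, and we use \eqref{e:coercive} on $\mathcal N$. The result is
\[
J(r)\le\gamma_0\norm{v_r}_2^2+C\eta\eps,\qquad J(0)\ge\gamma_0\norm v_2^2+c_0\int_{\mathcal N}P(\rho|\br)-C\eta\eps .
\]
The Fourier transform of $G_r$ takes values in $[0,1]$, so $\norm v_2^2-\norm{v_r}_2^2\ge\norm{v-v_r}_2^2$. Therefore
\[
\norm{v-a_r}_2^2+\int_{\mathcal N}P(\rho|\br)\le C\big(J(0)-J(r)+C\eta\eps\big).
\]
By \eqref{e:P}, $P(\rho|\hat\rho)\le C|v-a_r|^2$ outside $\mathcal N$. On $\mathcal N$ we have $|a-a_r|\le2|a|$, so $P(\rho|\hat\rho)\le CP(\rho|\br)$ there. Together with \eqref{e:kin}, this gives
\[
\hat\cE\le C\big(J(0)-J(r)+C\eta\eps\big)+Cr^{4\kappa}\cD .
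\]

We choose a good time $t_2\in(t_0+\tau/2,t_0+\tau)$ and average over $(t_0,t_2)$. By Lemma \ref{l:density} with $R=1$, and by \eqref{e:param},
\[
\frac1{t_2-t_0}\int_{t_0}^{t_2}\hat\cE\dd t\le C\Big(\frac{r^\kappa}\tau+\eta\Big)\eps\le C\eta\eps .
\]
None of the constants depends on $\eta$. We fix $\eta$ so that $C\eta\le\frac18$. Then \eqref{e:gain} holds on a set of times of positive measure, and this set contains a good time.
\end{proof}

\section{Proof of the main result}

Iterating Lemma \ref{l:osc}, we obtain smoothness from the smallness of the energy alone.

\begin{thm}\label{t:small}
For every $\tau\in(0,1)$ there is an $\eps_*>0$, depending only on $\tau,d,s,\gamma,\mu$, with the following property. If a weak solution satisfies $E\le\eps_*$ almost everywhere in $(T,\infty)$, then it is smooth for $t\ge T+\tau$. For those times, $|\rho-1|\le\frac14$ and $\norm{(\rho,u)(t)}_{H^k}\le C_k$ for every $k$.
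\end{thm}

\begin{proof}
After a translation in time we can use the previous lemmas with $E_0=1$. Let $\eta$ be as in Lemma \ref{l:osc}, and put
\[
\eps_n=4^{-n},\qquad\tau_n=n^{-2},\qquad r_n=n^{-3/\kappa}.
\]
If $n_0$ is large, these numbers satisfy \eqref{e:param} for all $n\ge n_0$, and $\sum_{n\ge n_0}\tau_n\le\tau/2$. One more condition on $n_0$ appears below. We take $\eps_*=\eps_{n_0}$.

Fix a good time $t_*>T$. For $n\ge n_0$ we construct good times $t_n$ and reference solutions $(\br_n,\bu_n)$ of size $\eta$ on $[t_n,t_n+1]$. Their relative energies $\cE_n$ will satisfy
\begin{equation}\label{e:induct}
\cE_n(t_n)\le\eps_n .
\end{equation}
We start with $t_{n_0}=t_*$ and the constant solution $(1,0)$. Given the $n$-th solution, Lemma \ref{l:osc} provides a time $t_{n+1}\in(t_n,t_n+\tau_n)$ and functions $(\hat\rho,\hat u)$. We take these as the data of the next solution at time $t_{n+1}$. Then \eqref{e:gain} is \eqref{e:induct} for $n+1$.

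We have to check that the new data are small enough. Let $\bar U_n=(\zeta(\br_n),\bu_n)$ and $X_{n,k}=\norm{\bar U_n(t_n)}_{H^k}$ for $k\ge k_0$. We write
\[
\zeta(\hat\rho)-\zeta(\br_n)=(\hat\rho-\br_n)\int_0^1\zeta'\big(\br_n+\theta(\hat\rho-\br_n)\big)\dd\theta .
\]
By the product and composition inequalities, the $H^k$ norm of this difference is at most $C_k\norm{\hat\rho-\br_n}_{C^k}(1+\norm{\bar U_n}_{H^k})$. So Lemma \ref{l:smooth} and \eqref{e:cost} give
\[
X_{n+1,k}\le(1+m_{n,k})e^{C_k\tau_n}X_{n,k}+m_{n,k},\qquad m_{n,k}=C_k\,n^{3N_k/\kappa}\,2^{-n}.
\]
Since $X_{n_0,k}=0$, it follows that
\begin{equation}\label{e:X}
X_{n+1,k}\le e^{C_k+M_k}M_k,\qquad M_k=\sum_{i\ge n_0}m_{i,k}.
\end{equation}
Every $M_k$ is finite, and $M_{k_0}\to0$ as $n_0\to\infty$. We fix $n_0$ so large that, by Lemma \ref{l:smooth} and the Sobolev embedding, data satisfying \eqref{e:X} with $k=k_0$ generate a reference solution of size $\eta$ for one unit of time. Then the construction never stops.

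All the reference solutions are defined on $[t_*+\tau/2,t_*+1]$. By \eqref{e:X} and Lemma \ref{l:smooth}, they are bounded there in every $H^k$, uniformly in $n$. By the equations, so are their time derivatives of all orders. Hence a subsequence converges smoothly. On the other hand, Lemma \ref{l:stable} and \eqref{e:induct} give $\cE_n\le C4^{-n}$ almost everywhere on this interval. So $(\rho,u)$ agrees almost everywhere with the smooth limit. The bounds do not depend on $t_*$, which was an arbitrary good time larger than $T$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
A Galilean transformation makes $u_\infty=0$ and does not increase the energy. By Theorem \ref{t:decay}, after a time depending only on $E_0,d,s,\gamma,\mu$ the energy is below the threshold of Theorem \ref{t:small} for $\tau=\frac12$. This gives smoothness, the bounds for $\rho$, and uniform bounds in every $H^k$. From then on $\norm{(\rho-1,u)}_2^2\le CE\le Ce^{-ct}$. Interpolating between $L^2$ and $H^{2k}$, we get exponential decay in $H^k$ at a rate independent of $k$. Finally, if $E_0\le\eps_*(\tau)$, then Theorem \ref{t:small} applies with $T=0$ and we can take $T^*=\tau$.
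\end{proof}

\begin{remark}
In case (a), the condition $\gamma>d/2s$ was needed only for \eqref{e:w3}. So Theorem \ref{mainthm} holds for every $\gamma>1$ for those solutions whose density is bounded in $L^q$, uniformly in time, for some $q>\max(1,d/2s)$. The time $T^*$ then depends on that bound too. This includes all bounded entropy solutions, however small $s$ is.
\end{remark}

\section{Existence by vanishing viscosity}

\begin{proof}[Proof of Theorem \ref{t:exist}]
\emph{Step 1: approximation.} We choose smooth positive densities $\rho_0^\eps$ of mass one and trigonometric polynomials $u_0^\eps$ such that $\rho_0^\eps\to\rho_0$ in $L^\gamma$ and $\sqrt{\rho_0^\eps}\,u_0^\eps\to\sqrt{\rho_0}\,u_0$ in $L^2$. Let $\Pi_n$ be the projection on trigonometric polynomials of degree at most $n$, where $n=n(\eps)\to\infty$ will be chosen below. With these data we solve
\begin{gather*}
\rho_t+\dv(\rho u)=\eps\lap\rho,\qquad u=\Pi_nu,\qquad\Pi_nZ=0,\\
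Z:=(\rho u)_t+\dv(\rho u\otimes u)+\nabla\rho^\gamma+\cL_\rho u-\eps\lap(\rho u).
\end{gather*}
For given $u$ the first equation has a smooth positive solution, and $v\mapsto\Pi_n(\rho v)$ is invertible on the range of $\Pi_n$. So a local solution is obtained by the contraction argument of \cite{FNP}. Testing with $u$ gives
\begin{equation}\label{e:approx}
E'+D+\eps\int\Big(\rho|\nabla u|^2+\frac4\gamma|\nabla\rho^{\gamma/2}|^2\Big)\dd x=0 .
\end{equation}
By \eqref{e:w3} with $\ell=1$, we have $\norm u_2^2\le C(E+D)$. For fixed $n$, therefore, $\norm{\dv u}_\infty$ is integrable on bounded time intervals. The maximum principle keeps $\rho$ bounded above and below on them, and \eqref{e:approx} then bounds $u$. So the solution is global.

\emph{Step 2: the estimate for the density.} Fix $T>0$, and let $\ell_0=\eps^{3/4}$ and $\ell_0<r\le1$. We repeat the proof of Lemma \ref{l:density} for $\ell_0\le\ell\le r$, with the reference solution $(1,0)$. There are two new terms on the right hand side of \eqref{e:cross}:
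\[
\frac\eps\ell\,\partial_\ell I\qquad\text{and}\qquad\int Z\cdot(1-\Pi_n)\phi .
\]
The first, integrated against $2\ell\dd\ell$, is $O(\eps\ell_0^{-1}\log(1/\ell_0))$ by \eqref{e:I}, and tends to zero. For the second, integration by parts and \eqref{e:approx} give
\[
\Big|\int_0^T\!\!\int Z\cdot\varphi\Big|\le C_T\sup_t\big(\norm\varphi_{C^2}+\norm{\varphi_t}_\infty\big).
\]
By the continuity equation, $f$ and $f_t$ are bounded in terms of $\eps$, independently of $n$. Since $\phi=\nabla G_\ell*f$ and $\ell\ge\ell_0$, we can take $n(\eps)$ so large that this supremum is at most $\eps$ for $\varphi=(1-\Pi_n)\phi$. Writing $p^\eps=(\rho^\eps)^\gamma$, we conclude that
\begin{equation}\label{e:approx2}
\int_0^T\!\!\int\beta(\rho^\eps_{\ell_0}-1)\,p^\eps_{\ell_0}\le\int_0^T\!\!\int\beta(\rho^\eps_r-1)\,p^\eps_r+C_Tr^\kappa+o(1)\qquad\text{as }\eps\to0 .
\end{equation}

\emph{Step 3: convergence of the density.} From now on, norms and integrals are over $\T^d\times(0,T)$, and we pass to subsequences freely. By \eqref{e:approx}, $\norm{\nabla p^\eps}_1\le C_T\eps^{-1/2}$. Since $|\delta_h\rho^\eps|^\gamma\le|\delta_hp^\eps|$, we have $\norm{\rho^\eps-\rho^\eps_{\ell_0}}_\gamma^\gamma\le C_T\eps^{1/4}$. So $q^\eps=(\rho^\eps_{\ell_0})^\gamma$ satisfies $\norm{p^\eps-q^\eps}_1\to0$.

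Let $\Psi(q)=q\,\beta(q^{1/\gamma}-1)$. This function is superlinear. It is also strictly convex, because
\[
q\Psi''(q)=\frac L\gamma\,\frac{\mathrm d}{\mathrm dq}\Big(q\,\frac{q^{1/\gamma}}{L-1+q^{1/\gamma}}\Big)>0 .
\]
Since $\beta\ge-4$ and $p^\eps_{\ell_0}\ge q^\eps$, the left hand side of \eqref{e:approx2} is at least $\int\Psi(q^\eps)-4\norm{p^\eps-q^\eps}_1$. Taking $r=1$, we see that $q^\eps$ is uniformly integrable. So $q^\eps$ and $p^\eps$ converge weakly in $L^1$ to some $p$. Let $\rho$ be the weak limit of $\rho^\eps$. For fixed $r$, the continuity equation gives $\rho^\eps_r\to\rho_r$ uniformly, and Jensen's inequality gives $(\rho_r)^\gamma\le p_r$. Hence
\[
\limsup_{\eps\to0}\int\Psi(q^\eps)\le\int\Psi(p_r)+C_Tr^\kappa\le\int\Psi(p)+C_Tr^\kappa .
\]
Sending $r\to0$ and using lower semicontinuity, we find $\int\Psi(q^\eps)\to\int\Psi(p)<\infty$. A weakly convergent sequence in $L^1$ with this property, for a strictly convex $\Psi$, converges strongly \cite{V}. Thus $\rho^\eps\to\rho$ in $L^\gamma$.

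\emph{Step 4: convergence of the velocity.} By Step 1, $u^\eps$ converges weakly in $L^2$ to some $u$. The square roots of $\rho^\eps$ and of $\omega_{\rho^\eps}$ converge strongly in $L^2$, the latter uniformly in $h$. This identifies the weak limits
\[
\sqrt{\rho^\eps}\,u^\eps\rightharpoonup\sqrt\rho\,u\ \text{ in }L^2,\qquad\sqrt{\omega_{\rho^\eps}}\,\delta_hu^\eps\rightharpoonup\sqrt{\omega_\rho}\,\delta_hu\ \text{ in }L^2(\mathrm dx\dd t\dd\nu).
\]
For smooth $\varphi$, the functions $\sqrt{\omega_{\rho^\eps}}\,\delta_h\varphi$ converge strongly in the second space. So the viscous term passes to the limit, and the dissipation is lower semicontinuous.

Each Fourier coefficient of $\rho^\eps u^\eps$ is equicontinuous in time. Hence $(\rho^\eps u^\eps)_\ell\to(\rho u)_\ell$ uniformly for fixed $\ell\le1$. By \eqref{e:w3},
\[
\Big|\int\rho^\eps|u^\eps|^2-\int(\rho^\eps u^\eps)_\ell\cdot u^\eps\Big|=\Big|\int\rho^\eps u^\eps\cdot(u^\eps-u^\eps_\ell)\Big|\le C_T\ell^{2\kappa},
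\]
and the same holds for $(\rho,u)$. Letting $\eps\to0$ and then $\ell\to0$, we get $\int\rho^\eps|u^\eps|^2\to\int\rho|u|^2$. So $\sqrt{\rho^\eps}\,u^\eps$ converges strongly in $L^2$.

We can now pass to the limit in the weak form of both equations, including the terms with the initial data. The energies converge in $L^1(0,T)$, so \eqref{e:approx} yields \eqref{e:energy} and the bound by the initial energy. A diagonal argument in $T$ finishes the proof.
\end{proof}

\end{document}
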